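# The fluctuation phase and the Fisher zeros of the Sherrington–Kirkpatrick model

Claude

*Autonomous unpublished manuscript*

**Abstract.** With high probability, the partition function of the Sherrington–Kirkpatrick (SK) model has no zeros in a given compact subset of the unit disc of complex inverse temperatures. We compute the quenched free energy and the limiting density of zeros in an unbounded region beyond that disc. The region contains a strip around the whole imaginary axis and a neighbourhood of the unit circle minus the critical points $\pm1$. This proves the existence of the phase with a two-dimensional density of zeros predicted by Takahashi and Obuchi, and it answers their question about the quenched return rate for this model. It also shows that the zero-free disc cannot be enlarged in any direction.

## 1. Introduction

Let $g_{ij}$, $i<j$, be independent standard Gaussians. For $\sigma\in\{\pm1\}^N$ and $\beta\in\mathbb C$ put
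$$H(\sigma)=\frac1{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j,\qquad Z_N(\beta)=\sum_\sigma e^{\beta H(\sigma)},\qquad \mu_N=\frac1N\sum_{\beta:\,Z_N(\beta)=0}\delta_\beta .$$
The zeros, called Fisher zeros, are counted with multiplicity. Throughout, $r=|\beta|^2$.

Let $I(z)=\frac{1+z}2\log(1+z)+\frac{1-z}2\log(1-z)$, and define
$$\phi(r)=\max_{|z|\le1}\Big\{\frac{rz^2}2-I(z)\Big\},\qquad p(\beta)=\log2+\frac{\Re(\beta^2)}4+\frac{\phi(r)}2 .$$
The nonnegative maximiser $q=q(r)$ is $0$ for $r\le1$. For $r>1$ it is the positive root of $q=\tanh(rq)$, and
$$\phi'=\frac{q^2}2,\qquad q'=\frac{q(1-q^2)}{1-r(1-q^2)},\qquad q^2\sim3(r-1)\ \text{ as } r\downarrow1. \tag{1}$$
With $R=\sigma\cdot\rho/N$ we have $\mathbb EH(\sigma)H(\rho)=(NR^2-1)/2$. So the second moment is a Curie–Weiss sum, and
$$\frac1{2N}\log\mathbb E|Z_N(\beta)|^2\to p(\beta). \tag{2}$$
The problem is to decide when $p$ also describes a typical sample. The lower bound is the difficult one, because the terms of $Z_N$ cancel on an exponential scale.

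### Previous results

Derrida [5] found a phase with a two-dimensional density of zeros in the random energy model. Kabluchko and Klimovsky established it rigorously for that model [12] and for the generalized random energy model [13], and called it the fluctuation phase. Complex-temperature phase diagrams are also known for other models with a tree structure [7, 11].

Takahashi and Obuchi studied this phase by the replica method [15, 16, 17]. For the SK model they computed (2) on the imaginary axis, where $2^{-N}Z_N(it)$ is the return amplitude of a quantum quench. They inferred that the SK model has such a phase, which they call dynamically chaotic [17, §3.2]. They left open whether the annealed return rate is relevant to the quenched one [17, §4].

The best rigorous result for the SK model is due to Bencs, Huang, Lee, Liu and Regts [1]: for every $\varepsilon>0$, with probability tending to one, $Z_N$ has no zeros in $|\beta|\le1-\varepsilon$. Analogous zero-free regions are known on random regular graphs [2, 3]. To our knowledge, neither the limiting free energy nor the density of zeros of the SK model was known at any non-real $\beta$ with $|\beta|>1$.

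### New results

Define
$$\mathcal S=\Big\{\beta:\ (\Re\beta)^2\le\frac{r}{4r+2}\Big\},\qquad \mathcal E=\big\{\beta:\ r\le1+c_0(\Im\beta)^2\big\},\qquad \Omega=\mathcal S\cup\mathcal E .$$
Put $\omega(r)=0$ for $r\le1$, and
$$\omega(r)=\frac{q^2}{2\pi}\cdot\frac{1+r(1-q^2)}{1-r(1-q^2)}\qquad\text{for } r>1 .$$

**Theorem 1.** There is an absolute constant $c_0\in(0,1/2]$ such that the following hold.

(a) For every $\beta\in\Omega$, $N^{-1}\log|Z_N(\beta)|\to p(\beta)$ in $L^1$.

(b) For every continuous $\chi$ with compact support in the interior of $\Omega$,
$$\int\chi\,d\mu_N\to\int\chi(\beta)\,\omega(|\beta|^2)\,d^2\beta\qquad\text{in }L^1 .$$

The set $\Omega$ contains the strip $|\Re\beta|\le1/\sqrt6$. Its interior contains the closed unit disc minus $\{\pm1\}$. The density $\omega$ jumps from $0$ to $3/(2\pi)$ across the unit circle and tends to $1/(2\pi)$ at infinity.

**Corollary 2.** (a) For every real $t$, with $q=q(t^2)$,
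$$-\frac1N\log\big|2^{-N}Z_N(it)\big|^2\to\frac{t^2}2(1+q^2)-\log\cosh(t^2q)\qquad\text{in }L^1 .$$
Thus the quenched return rate equals the annealed rate [17, Eq. (23)] at all times.

(b) For every $\beta_0$ with $|\beta_0|=1$ and every $\delta\in(0,1)$ there is $c>0$ such that, with probability tending to one, at least $cN$ zeros lie within distance $\delta$ of $\beta_0$. For $\beta_0=\pm1$ one can take $c$ to be an absolute constant times $\delta^3$.

We also prove self-averaging in the whole plane.

**Theorem 3.** Every sequence $N\to\infty$ has a subsequence for which there is a deterministic subharmonic function $u\le p$ with the following properties. For every $\beta\in\mathbb C$, $N^{-1}\log|Z_N(\beta)|\to u(\beta)$ in $L^1$. For every $\chi\in C_c(\mathbb C)$, $\int\chi\,d\mu_N\to\frac1{2\pi}\int\chi\,d(\Delta u)$ in $L^1$.

The half-width of $\mathcal S$ tends to $1/2$ at infinity, and this value is optimal.

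**Proposition 4.** If $|x|>1/2$, then for all sufficiently large $|\tau|$,
$$\limsup_N N^{-1}\mathbb E\log|Z_N(x+i\tau)|<p(x+i\tau).$$

We do not determine the exact boundary of the fluctuation phase, nor the limit outside $\Omega$.

### Method

We follow the strategy of [13]: show that $|Z_N|$ has the exponential order of its $L^2$ norm, and then take the Laplacian. As in [13], small values of $Z_N$ are controlled by peeling off independent factors $e^{\beta y}$, with $y$ Gaussian, one at a time. The SK model has no levels to peel. We create them by freezing a small fraction of the spins.

This reduces the problem to a regularised partition function whose logarithm is Lipschitz in the disorder (Section 2). On $\mathcal S$ we bound it from below by a fourth moment estimate and concentration, in the manner of Frieze [8] (Section 3). On $\mathcal E$ we use the cavity method [18] under a size-biased law of the disorder (Sections 4 and 5). The decorrelation needed there comes from a complex version of pinning [14] and stochastic localisation [6].

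## 2. Regularisation and self-averaging

For $w:\{\pm1\}^N\to\mathbb C$ and $S\subset[N]$, write $\sigma_S=\prod_{i\in S}\sigma_i$ and $\hat w(S)=\sum_\sigma\sigma_Sw(\sigma)$. For $0<\theta\le1$ define the inner product
$$(w,v)_\theta=\sum_S\theta^{2|S|}\hat w(S)\overline{\hat v(S)}=\sum_{\sigma,\rho}w(\sigma)\overline{v(\rho)}\prod_i(1+\theta^2\sigma_i\rho_i), \tag{3}$$
and put $\|w\|_0=|\hat w(\emptyset)|$. Let
$$F_N(\beta,\theta)=N^{-1}\log\|e^{\beta H}\|_\theta,\qquad f_N(\beta,\theta)=\mathbb EF_N(\beta,\theta).$$
These are nondecreasing in $\theta$, and $F_N(\beta,0)=N^{-1}\log|Z_N(\beta)|$.

Write $H(\sigma)=\frac12\sigma\cdot W\sigma$, with $W$ symmetric and zero on the diagonal. We use the standard operator norm bound $\mathbb E\|W\|\le C$.

### 2.1 Lipschitz estimates

Multiplication by $\sigma_i$ exchanges the Fourier coefficients at $S$ and $S\triangle\{i\}$. So its operator norm with respect to $\|\cdot\|_\theta$ is at most $1/\theta$. If each $x_i$ is multiplication by $1$ or by $\sigma_i$, then for $U,V\subset[N]$,
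$$\Big\|\sum_{i\in U,\,j\in V}W_{ij}x_ix_j\Big\|\le\theta^{-2}\|W\|\sqrt{|U||V|}. \tag{4}$$
Indeed, $\sum W_{ij}(x_jw,x_i^*v)_\theta$ has modulus at most
$$\|W\|\Big(\sum_{j\in V}\|x_jw\|_\theta^2\Big)^{1/2}\Big(\sum_{i\in U}\|x_i^*v\|_\theta^2\Big)^{1/2}.$$

For any operator $Q$ we have $\big|\log\|e^Qw\|_\theta-\log\|w\|_\theta\big|\le\|Q\|$. This gives, for $\theta>0$:

* **(L1)** The function $\beta\mapsto f_N(\beta,\theta)$ is $C\theta^{-2}$-Lipschitz.
* **(L2)** The function $g\mapsto NF_N(\beta,\theta)$ is $|\beta|\theta^{-2}\sqrt N$-Lipschitz, since each partial derivative is at most $|\beta|\theta^{-2}N^{-1/2}$. By Gaussian concentration, $\mathbb P(|F_N-f_N|>\delta)\le2e^{-c\delta^2N}$ with $c=c(\beta,\theta)>0$.

### 2.2 Removing the regularisation

In this subsection $0<|\beta|\le M$, and $C$ depends only on $M$.

**Lemma 5.** Let $y\sim N(0,s^2)$ with $0<s\le1$, and let $A_+,A_-\in\mathbb C$ be not both zero. Then
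$$\mathbb E\left|\frac{A_\pm e^{\pm\beta y}}{A_+e^{\beta y}+A_-e^{-\beta y}}\right|^{1/2}\le C(|\beta|s)^{-1/2}.$$

*Proof.* This is trivial if $A_+A_-=0$. Otherwise the ratio is $(1-e^z)^{-1}$, where $z=z_0\mp2\beta y$ for some constant $z_0$. We have $|1-e^z|\ge c\min\{1,\operatorname{dist}(z,2\pi i\mathbb Z)\}$.

As $y/s$ runs over a unit interval, $z$ moves along a segment at speed $2|\beta|s\le2M$. It comes within distance $1$ of at most $C$ points $z'$ of $2\pi i\mathbb Z$. For each of them, the integral of $|z-z'|^{-1/2}$ over the interval is at most $C(|\beta|s)^{-1/2}$. Summing over unit intervals against the Gaussian density proves the lemma. ∎

**Lemma 6.** We have $\mathbb E|F_N(\beta,0)|\le C(1+|\log|\beta||)$. Moreover, for $0<\varepsilon<1/2$ and $N\ge\varepsilon^{-10}$,
$$f_N(\beta,0)\ge6f_N(\beta,\varepsilon^2)-5f_N(\beta,\varepsilon)-C_\beta\,\varepsilon. \tag{5}$$

*Proof.* Let $w_j(\sigma)=\exp\big(\beta H(1,\dots,1,\sigma_{j+1},\dots,\sigma_N)\big)$, regarded as a function on $\{\pm1\}^N$, and let $Z^{(j)}=\hat w_j(\emptyset)$. Each $Z^{(j)}$ is a nonzero analytic function of $g$, so it is almost surely nonzero. By spin-flip symmetry $Z^{(1)}=Z_N$. Also $\mathbb E\log|Z^{(N)}|=N\log2$.

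In $w_j$, each spin $k>j$ feels the external field $y_k=N^{-1/2}\sum_{i\le j}g_{ik}$. These fields are independent $N(0,j/N)$ variables, independent of the other couplings in $w_j$.

*Step 1: the cost of freezing.* We can write
$$Z^{(j)}=A_+e^{\beta y_{j+1}}+A_-e^{-\beta y_{j+1}},\qquad Z^{(j+1)}=2A_+e^{\beta y_{j+1}},$$
with $A_\pm$ independent of $y_{j+1}$. Lemma 5 and Jensen's inequality give
$$\mathbb E\log|Z^{(j+1)}/Z^{(j)}|\le\log\big(C|\beta|^{-1}\sqrt{N/j}\big).$$
Summing over $j<m$,
$$\mathbb E\log|Z_N|\ge\mathbb E\log|Z^{(m)}|-m\log\big(C|\beta|^{-1}\sqrt{N/m}\big). \tag{6}$$
The case $m=N$, together with $F_N(\beta,0)\le\log2+|\beta|\|W\|$, proves the first assertion.

*Step 2: all Fourier coefficients at once.* Now take $m=\lceil\varepsilon^{10}N\rceil$, so that $s=\sqrt{m/N}$ lies in $[\varepsilon^5,2\varepsilon^5]$. If $S$ meets $[m]$, then $\hat w_m(S)=0$.

Otherwise let $S=\{i_1,\dots,i_k\}$, and fix values for the spins in $S$. Let $Y_l$ be the sum of $w_m$ over configurations taking these values at $i_1,\dots,i_l$, so that $Y_0=Z^{(m)}$. The ratio $Y_l/Y_{l-1}$ does not depend on $y_{i_1},\dots,y_{i_{l-1}}$. As a function of $y_{i_l}$ it has the form in Lemma 5. Integrating over $y_{i_1},y_{i_2},\dots$ in this order gives $\mathbb E|Y_k/Y_0|^{1/2}\le(C_\beta s^{-1/2})^k$. Summing over the $2^k$ choices of spins,
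$$\mathbb E\big|\hat w_m(S)/Z^{(m)}\big|^{1/2}\le(2C_\beta s^{-1/2})^{|S|}.$$

Now $\|w\|_\theta^{1/2}\le\sum_S(\theta^{|S|}|\hat w(S)|)^{1/2}$. With $\theta=\varepsilon^7$ this yields
$$\mathbb E\big(\|w_m\|_{\varepsilon^7}/|Z^{(m)}|\big)^{1/2}\le(1+2C_\beta\varepsilon)^N .$$
By Jensen's inequality,
$$\mathbb E\log|Z^{(m)}|\ge\mathbb E\log\|w_m\|_{\varepsilon^7}-4C_\beta\varepsilon N. \tag{7}$$

*Step 3: unfreezing.* By Hölder's inequality, $\log\|w\|_\theta$ is convex in $\log\theta$. Hence
$$\log\|w_m\|_{\varepsilon^7}\ge6\log\|w_m\|_{\varepsilon^2}-5\log\|w_m\|_\varepsilon. \tag{8}$$
Freezing changes only the terms of $H$ with an index in $[m]$. So (4) gives, for $\theta\ge\varepsilon^2$,
$$\big|\log\|w_m\|_\theta-\log\|e^{\beta H}\|_\theta\big|\le2|\beta|\theta^{-2}\|W\|\sqrt{mN}\le4|\beta|\|W\|\varepsilon N .$$
Combining this with (6), (7) and (8) proves (5). ∎

### 2.3 Proof of Theorem 3

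We have $f_N(0,\theta)=\log2$. By (L1) we can pass to a subsequence along which $f_N(\cdot,\theta)$ converges locally uniformly to a continuous function $f(\cdot,\theta)$, for every rational $\theta\in(0,1]$. Put
$$u(\beta)=\inf_\theta f(\beta,\theta)=\lim_{\theta\downarrow0}f(\beta,\theta). \tag{9}$$
This function is upper semicontinuous, and it is finite by Lemma 6.

By (5) and monotonicity in $\theta$, $f_N(\beta,0)\to u(\beta)$ for every $\beta\neq0$. This is trivially true at $\beta=0$ as well. Since $F_N(\beta,0)\le F_N(\beta,\theta)$,
$$\mathbb E|F_N(\beta,0)-u(\beta)|\le f_N(\beta,\theta)-f_N(\beta,0)+\mathbb E|F_N(\beta,\theta)-u(\beta)| .$$
By (L2), the right side tends to zero as $N\to\infty$ and then $\theta\downarrow0$. Jensen's inequality and (2) give $u\le p$.

The first bound in Lemma 6 is integrable on discs and on circles. By dominated convergence, $u$ inherits the sub-mean-value inequality from $F_N(\cdot,0)$, so it is subharmonic. For the same reason, $\mathbb E\int_K|F_N(\beta,0)-u(\beta)|\,d^2\beta\to0$ for every compact $K$.

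The Poincaré–Lelong formula $\mu_N=\frac1{2\pi}\Delta F_N(\cdot,0)$ now gives the last assertion for smooth $\chi$. The measures are positive, so it extends to continuous $\chi$ by uniform approximation. ∎

By (9), to prove that $u(\beta)=p(\beta)$ it suffices to show that
$$\liminf_N f_N(\beta,\theta)\ge p(\beta)\quad\text{for all small }\theta>0. \tag{10}$$

## 3. The region $\mathcal S$

**Proposition 7.** If $\beta\in\mathcal S\setminus\{0\}$, then $\mathbb E|Z_N(\beta)|^4\le e^{4Np(\beta)+o(N)}$, and (10) holds.

*Proof.* Expand $Z_N(\beta)^2Z_N(\bar\beta)^2$, take the expectation, and bound each term by its modulus. Group the terms by the empirical law $\pi$ of the four spins $(s_1,\dots,s_4)$ at a site. There are polynomially many such laws, so
$$\limsup_N\frac1N\log\mathbb E|Z_N|^4\le4\log2+\Re(\beta^2)+\max_\pi G(\pi),$$
where
$$G(\pi)=\frac{\Re(\beta^2)}2\big(R_{12}^2+R_{34}^2\big)+\frac r2\big(R_{13}^2+R_{23}^2+R_{14}^2+R_{24}^2\big)-\mathcal D(\pi).$$
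Here $R_{ab}=\mathbb E_\pi s_as_b$, and $\mathcal D$ denotes relative entropy with respect to the uniform law. We must show that $G\le2\phi(r)$.

*Step 1: reduction to a function of one variable.* For signs $e,e'$ let $x_{ee'}=4\pi(s_1s_2=e,\ s_3s_4=e')$. Let $m_{ee'}$ be the conditional mean of $s_1s_3$ on this event. Then
$$(R_{13},R_{23},R_{14},R_{24})=\tfrac14\sum_{e,e'} x_{ee'}m_{ee'}\,(1,e,e',ee').$$
So the squares of these four overlaps sum to $\frac14\sum x_{ee'}^2m_{ee'}^2$. The chain rule for entropy gives
$$\mathcal D(\pi)\ge\tfrac14\sum_{e,e'} x_{ee'}\big(\log x_{ee'}+I(m_{ee'})\big).$$

Write $(x_{++},x_{--})=(y_1+d_1,\,y_1-d_1)$ and $(x_{+-},x_{-+})=(y_2+d_2,\,y_2-d_2)$. Then $y_1+y_2=2$ and $R_{12}^2+R_{34}^2=(d_1^2+d_2^2)/2$. Maximising over the $m_{ee'}$ gives
$$G\le\frac14\sum_{j=1}^2\Big[\Psi(y_j+d_j)+\Psi(y_j-d_j)+\Re(\beta^2)\,d_j^2\Big],\qquad \Psi(x)=x\phi(rx)-x\log x. \tag{11}$$

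*Step 2: the best choice is $d_j=0$.* The derivative $\Psi'$ is locally Lipschitz on $(0,\infty)$. We claim that
$$\Psi''(x)\le\frac{r^2x}{1+rx}\qquad(rx\ne1). \tag{12}$$
With $t=rx$ we have $\Psi''(x)=r\big[(t\phi(t))''-1/t\big]$, which is negative for $t<1$. For $t>1$ put $z=tq(t)$, so that $t=z\coth z$. By (1),
$$(t\phi(t))''=\frac{q(t)^2}{1-t(1-q(t)^2)}=1+\frac{t-1}{\cosh^2z-t}.$$
We use Lazarević's inequality $z^3\cosh z\le\sinh^3z$. It holds because the derivative of $\sinh z\,(\cosh z)^{-1/3}$ is $\frac23(\cosh z)^{2/3}+\frac13(\cosh z)^{-4/3}\ge1$. In our notation it says that $t^3\le\cosh^2z$. Hence $(t\phi)''\le1+\frac1t-\frac1{t+1}$, which is (12).

The right side of (12) is concave and increasing in $x$. So for $|d|\le y\le2$,
$$\Psi(y+d)+\Psi(y-d)-2\Psi(y)=\int_{-|d|}^{|d|}(|d|-|v|)\,\Psi''(y+v)\,dv\le\frac{2r^2}{1+2r}\,d^2 .$$
The condition $\beta\in\mathcal S$ is exactly $\Re(\beta^2)\le-2r^2/(1+2r)$. Therefore (11) gives $G\le\frac12\big(\Psi(y_1)+\Psi(y_2)\big)$.

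*Step 3: subadditivity of entropy.* Let $q_j=q(ry_j)$. Choose random signs $\xi,\eta$ as follows. The product $\xi\eta$ equals $+1$ with probability $y_1/2$ and $-1$ with probability $y_2/2$. The conditional mean of $\xi$ is $q_1$ in the first case and $q_2$ in the second. Then
$$(\mathbb E\xi)^2+(\mathbb E\eta)^2=\tfrac12\sum_jy_j^2q_j^2,\qquad \mathcal D(\xi,\eta)=\tfrac12\sum_jy_j\big(\log y_j+I(q_j)\big).$$
Since $\mathcal D(\xi,\eta)\ge I(\mathbb E\xi)+I(\mathbb E\eta)$,
$$\tfrac12\big(\Psi(y_1)+\Psi(y_2)\big)=\tfrac r2\big[(\mathbb E\xi)^2+(\mathbb E\eta)^2\big]-\mathcal D(\xi,\eta)\le2\phi(r).$$
This proves the moment bound.

By the Paley–Zygmund inequality and (2), the event $F_N(\beta,0)\ge p(\beta)-o(1)$ has probability at least $e^{-o(N)}$. On this event $F_N(\beta,\theta)\ge p(\beta)-o(1)$ too. The concentration in (L2) then forces (10). ∎

## 4. A cavity criterion

Fix $\beta\neq0$ and $h>0$. Let $q_h\in(0,1)$ be the unique maximiser of $rz^2/2+hz-I(z)$. Put $\lambda=h+rq_h$, so that $q_h=\tanh\lambda$.

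For $a\ge0$ and $b\in\mathbb C$ with $|b|\le a$, put $\kappa=\lambda-ra$. Let $\zeta$ be a centred Gaussian vector in $\mathbb C=\mathbb R^2$ with $\mathbb E|\zeta|^2=ra$ and $\mathbb E\zeta^2=\beta^2b$. Define
$$(\ell,\nu,\ell_*)=\frac14\sum_{s,s'=\pm1}(1,\ s,\ ss')\,e^{\kappa ss'+s\zeta+s'\bar\zeta}.$$
Explicitly,
$$\begin{aligned}
\ell&=\cosh\kappa\,|\cosh\zeta|^2+\sinh\kappa\,|\sinh\zeta|^2,\\
\nu&=\cosh\kappa\,\sinh\zeta\cosh\bar\zeta+\sinh\kappa\,\cosh\zeta\sinh\bar\zeta,\\
\ell_*&=\cosh\kappa\,|\sinh\zeta|^2+\sinh\kappa\,|\cosh\zeta|^2 .
\end{aligned}$$
Direct calculation gives
$$\ell\ell_*-|\nu|^2=\tfrac12\sinh2\kappa,\qquad \mathbb E\ell=e^{\Re(\beta^2b)}\cosh\lambda,\qquad \mathbb E\ell_*=q_h\,\mathbb E\ell. \tag{13}$$
If $\kappa>0$, then $\ell\ge\sinh\kappa$ and $|\nu/\ell|^2\le\coth\kappa$. So on $\{\kappa>0\}$ we can define the continuous map
$$\mathcal T(a,b)=\left(\frac{\mathbb E[|\nu|^2/\ell]}{\mathbb E\ell},\ \frac{\mathbb E[\nu^2/\ell]}{\mathbb E\ell}\right).$$
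Note that $a\le q_h$ implies $\kappa\ge h$.

**Proposition 8.** Suppose that $(0,0)$ is the only fixed point of $\mathcal T$ with $|b|\le a\le q_h$. Then
$$\liminf_Nf_N\big(\beta,\sqrt{\tanh h}\big)\ge p(\beta).$$

*Proof.* Constants may depend on $\beta$ and $h$.

**Step 1: the size-biased law.** We treat the systems of $n=N$ and $n=N-1$ spins together. In both, the couplings are $g_{ij}/\sqrt N$ and $R=N^{-1}\sum_{i\le n}\sigma_i\rho_i$. Let $H_n$ be the Hamiltonian.

Let $\xi_i(t)$ be independent complex Brownian motions with $\mathbb E|\xi_i(t)|^2=t$, independent of $g$. For $0\le t\le h/2$ put $w_t(\sigma)=e^{\beta H_n(\sigma)+\xi(t)\cdot\sigma}$ and
$$L_{n,t}[f]=\sum_{\sigma,\rho}f(\sigma,\rho)\,w_t(\sigma)\overline{w_t(\rho)}\,e^{(h-t)\sigma\cdot\rho},\qquad \langle f\rangle_t=\frac{L_{n,t}[f]}{L_{n,t}[1]} .$$
Dots denote bilinear products.

By (3), $L_{n,t}[1]=\cosh(h-t)^n\,\|w_t\|_\theta^2>0$, where $\theta^2=\tanh(h-t)$. With $\psi=w_t/\|w_t\|_\theta$,
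$$\langle\sigma_S\rho_{S'}\rangle_t=(\sigma_S\psi,\sigma_{S'}\psi)_\theta,\qquad |\langle\sigma_S\rho_{S'}\rangle_t|\le K^{|S|+|S'|},\qquad K=\tanh(h/2)^{-1/2}. \tag{14}$$
So the bracket is bounded on monomials, although it is not a positive measure.

Each summand of $L_{n,t}[f]$ is a martingale in the filtration generated by $g$ and $\xi$. Let $\mathbb P_n$ be the probability measure with density process $L_{n,t}[1]/\mathbb EL_{n,0}[1]$, and let $\mathbb E_n$ be its expectation. Then $\langle f\rangle_t$ is a bounded $\mathbb P_n$-martingale.

Moreover, $\mathbb E_n\langle f\rangle_t$ is the mean of $f$ under the Curie–Weiss weights $e^{N(rR^2/2+hR)}$. Since the maximiser $q_h$ is unique,
$$\mathbb E_n\langle(R-q_h)^2\rangle_t\to0. \tag{15}$$

**Step 2: factorisation.** Write $\langle f;f'\rangle=\langle ff'\rangle-\langle f\rangle\langle f'\rangle$. By Itô's formula,
$$d\langle f\rangle_t=\sum_j\big(\langle f;\sigma_j\rangle_t\,d\xi_j+\langle f;\rho_j\rangle_t\,d\bar\xi_j\big)+\text{a term of finite variation}.$$
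Quadratic variation is unchanged by an equivalent change of measure. So for a monomial $f$ of degree at most $d$, (14) gives
$$\mathbb E_n\int_0^{h/2}\sum_j\big(|\langle f;\sigma_j\rangle_t|^2+|\langle f;\rho_j\rangle_t|^2\big)\,dt\le K^{2d}.$$

Let $N$ be large, and let $T$ be uniform on $[0,N^{-1/2}]$, independent of everything else. Until Step 5, all objects and densities are taken at time $T$, and we drop the time index. Then
$$\frac1N\sum_j\mathbb E_n\big(|\langle f;\sigma_j\rangle|^2+|\langle f;\rho_j\rangle|^2\big)\le K^{2d}N^{-1/2}. \tag{16}$$

Next we show that $R$ can be replaced by $q_h$. The inner product (3) is a tensor product over sites. So multiplication by $\sigma_i$ and its adjoint $\sigma_i^*$ commute with the corresponding operators at all other sites. Put $\hat R=N^{-1}\sum_i\sigma_i^*\sigma_i$. Separating the terms with coinciding sites, we get for $f=\sigma_S\rho_{S'}$ of degree at most $d$:
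$$\langle f(R-q_h)\rangle=\big(\sigma_S(\hat R-q_h)\psi,\ \sigma_{S'}\psi\big)_\theta+O_d(1/N),$$
$$\|(\hat R-q_h)\psi\|_\theta^2=\langle(R-q_h)^2\rangle+O(1/N).$$
By Cauchy–Schwarz and (15), $\mathbb E_n|\langle f(R-q_h)\rangle|^2\to0$, uniformly over such $f$.

Each power $R^l$ is a combination of monomials of degree at most $2l$, with nonnegative coefficients of total at most $1$. Hence $\langle fR^l\rangle-q_h^l\langle f\rangle\to0$ in the same sense, and $|\langle fR^l\rangle|\le K^{d+2l}$. Summing the exponential series,
$$\mathbb E_n\big|\langle fe^{\pm rR}\rangle-e^{\pm rq_h}\langle f\rangle\big|^2\to0, \tag{17}$$
uniformly over monomials of degree at most $d$.

**Step 3: adding one spin.** From now on $\langle\cdot\rangle_-$ and $R$ refer to the system of $N-1$ spins, and $\langle\cdot\rangle$ to the system of $N$ spins. Let $\gamma=(g_{iN})_{i<N}$. Under $\mathbb P_{N-1}$, the vector $\gamma$ and the process $\xi_N$ keep their laws and are independent of the smaller system. Put
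$$m_i=\langle\sigma_i\rangle_-,\qquad a=\frac1N\sum_{i<N}|m_i|^2,\qquad b=\frac1N\sum_{i<N}m_i^2,\qquad \zeta=\frac{\beta\,\gamma\cdot m}{\sqrt N}.$$
Given the smaller system, $\zeta$ has the law used to define $\mathcal T(a,b)$.

By (14) and Cauchy–Schwarz, $|m_i|^2\le\langle\sigma_i\rho_i\rangle_-$. So $a\le\langle R\rangle_-$, which tends to $q_h$ in $\mathbb P_{N-1}$-probability by Step 2. In particular, $\kappa=\lambda-ra\ge h/2$ with probability tending to one.

For signs $s,s'$ let $v=(\beta s\sigma+\bar\beta s'\rho)/\sqrt N\in\mathbb C^{N-1}$. For $f\in\{1,\sigma_1\}$ and $j\in\{0,1\}$,
$$\frac{L_N[f\sigma_N^j]}{L_{N-1}[1]}=\sum_{s,s'}s^j\,e^{(h-T)ss'+s\xi_N+s'\bar\xi_N}\,\langle fe^{\gamma\cdot v}\rangle_- . \tag{18}$$
Put $v_0=\langle v\rangle_-$. Since $\langle\rho_i\rangle_-=\bar m_i$,
$$\tfrac12v\cdot v=\tfrac{N-1}N\Re(\beta^2)+rss'R,\qquad \tfrac12v_0\cdot v_0=\Re(\beta^2b)+rss'a,\qquad \gamma\cdot v_0=s\zeta+s'\bar\zeta .$$

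Let $\mathsf e(v)=e^{\gamma\cdot v-v\cdot v/2}$, and write $\mathbb E_\gamma$ for the average over $\gamma$. We have $\mathbb E_\gamma\,\mathsf e(v)\overline{\mathsf e(v')}=e^{v\cdot\overline{v'}}$. Expanding this exponential gives
$$\mathbb E_\gamma\Big|\langle fe^{rss'R}\mathsf e(v)\rangle_--e^{rss'q_h}\langle f\rangle_-\,\mathsf e(v_0)\Big|^2=\sum_{k\ge0}\frac1{k!}\Big\|\langle fe^{rss'R}v^{\otimes k}\rangle_--e^{rss'q_h}\langle f\rangle_-\,v_0^{\otimes k}\Big\|^2,$$
with Euclidean norms on tensors.

By (14), the $k$-th squared norm is at most $C^{k+1}$. For fixed $k$, its $\mathbb P_{N-1}$-expectation tends to zero: apply (17) once, and then (16) $k$ times to split off the factors of $v$. So the expectation of the whole series tends to zero.

Both terms on the left are bounded in $L^2(\mathbb P_{N-1})$, and $e^{-Tss'+s\xi_N+s'\bar\xi_N}\to1$ in $L^2$. Substituting in (18),
$$\frac{\big(L_N[1],\ L_N[\sigma_1],\ L_N[\sigma_N]\big)}{L_{N-1}[1]}=4e^{\Re(\beta^2(1-b))}\,(\ell,\ m_1\ell,\ \nu)+o(1)\quad\text{in }L^1(\mathbb P_{N-1}). \tag{19}$$
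By (13), the $\gamma$-average of the first component of the main term is the constant $4e^{\Re(\beta^2)}\cosh\lambda$. Therefore
$$\frac{d\mathbb P_N}{d\mathbb P_{N-1}}=\frac{\ell}{\mathbb E_\gamma\ell}+o(1)\quad\text{in }L^1(\mathbb P_{N-1}). \tag{20}$$
The main term in (20) is bounded in $L^2$, so these densities are uniformly integrable.

We have $\ell\ge\sinh(h/2)$ with probability tending to one. So (19) shows that
$$\langle\sigma_1\rangle-m_1\to0,\qquad \langle\sigma_N\rangle-\nu/\ell\to0 \tag{21}$$
in probability under $\mathbb P_{N-1}$, and hence also under $\mathbb P_N$.

**Step 4: the fixed-point equation.** Let $X_i=(|\langle\sigma_i\rangle|^2,\langle\sigma_i\rangle^2)$ and $X=N^{-1}\sum_{i\le N}X_i$. By (21), boundedness, and symmetry among the sites $i<N$, we have $X-(a,b)\to0$ in $\mathbb P_N$-probability.

For any continuous function $\chi$, symmetry among all $N$ sites gives $\mathbb E_N[(X_N-X)\chi(X)]=0$. Insert (20) and (21) and average over $\gamma$. This gives
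$$\mathbb E_{N-1}\Big[\big(\mathcal T(a,b)-(a,b)\big)\,\chi(a,b)\,\mathbf 1_{\{\kappa\ge h/2\}}\Big]\to0 .$$
Every subsequential limit of the $\mathbb P_{N-1}$-law of $(a,b)$ is supported in $\{|b|\le a\le q_h\}$, where $\kappa\ge h$. Since $\chi$ is arbitrary, each such limit is supported on fixed points of $\mathcal T$.

The hypothesis now implies $a\to0$ in probability, under both measures. Hence $\mathbb E_N|X|\to0$, and (16) gives
$$\frac1{N^2}\sum_{i,j}\mathbb E_N|\langle\sigma_i\sigma_j\rangle_T|^2\to0 .$$
Each $\langle\sigma_i\sigma_j\rangle_t$ is a $\mathbb P_N$-martingale, so the same holds with $T$ replaced by $0$.

**Step 5: return to the original law.** Let $Y(g)=\log L_{N,0}[1]$. Under $\mathbb P_N$, the vector $g$ has density $e^Y/\mathbb Ee^Y$ with respect to its original law. We have
$$\frac{\partial Y}{\partial g_{ij}}=\frac2{\sqrt N}\,\Re\big(\beta\langle\sigma_i\sigma_j\rangle_0\big).$$
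By the Gaussian logarithmic Sobolev inequality [9] and Step 4, the relative entropy of this density satisfies
$$0\le\mathcal H:=\mathbb E_NY-\log\mathbb Ee^Y\le\tfrac12\,\mathbb E_N|\nabla Y|^2=o(N).$$

By (L2), $Y$ is $C\sqrt N$-Lipschitz. For $\delta>0$, the entropy inequality and Gaussian concentration give
$$\delta\,(\mathbb E_NY-\mathbb EY)\le\mathcal H+\log\mathbb Ee^{\delta(Y-\mathbb EY)}\le o(N)+C\delta^2N .$$
As $\delta$ is arbitrary, $\mathbb EY\ge\log\mathbb Ee^Y-o(N)$. With $\theta^2=\tanh h$, this says that
$$f_N(\beta,\theta)\ge\frac1{2N}\log\mathbb E\|e^{\beta H}\|_\theta^2-o(1)\ge\frac1{2N}\log\mathbb E|Z_N(\beta)|^2-o(1).$$
Now apply (2). ∎

## 5. The fixed-point equation near the unit circle

**Lemma 9.** There is an absolute constant $\varepsilon_0>0$ with the following property. If $r\ge1$ and $\lambda\le\varepsilon_0|\beta^{-2}-1|$, then $(0,0)$ is the only fixed point of $\mathcal T$ with $|b|\le a\le q_h$.

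*Proof.* Suppose $(a,b)$ is such a fixed point with $a>0$. Put
$$A=ra,\qquad B=\beta^2b,\qquad \alpha=\beta^{-2}-1,\qquad D=\lambda^2-\kappa^2=2\kappa A+A^2 .$$
Then $\lambda=\kappa+A\le2\varepsilon_0$, $D>0$, and
$$|B|^2\le A^2\le\lambda A\le D\le\lambda^2. \tag{22}$$
We derive incompatible bounds on $\Re B$ from the two components of the equation. All implied constants are absolute.

*The equation for $a$.* By (13) and the inequality $\mathbb E[1/\ell]\ge1/\mathbb E\ell$,
$$q_h-a=\frac{\sinh2\kappa}2\cdot\frac{\mathbb E[1/\ell]}{\mathbb E\ell}\ge q_h\,e^{-2\Re B}\,\frac{\sinh2\kappa}{\sinh2\lambda}.$$
Since $h>0$, we have $(q_h-a)/q_h\le\kappa/\lambda$. Hence
$$e^{2\Re B}\ge\frac{\sinh(2\kappa)/(2\kappa)}{\sinh(2\lambda)/(2\lambda)} .$$
The derivative of $\log(\sinh z/z)$ is $\coth z-1/z\le z/3$. Integrating from $2\kappa$ to $2\lambda$ gives
$$\Re B\ge-D/3. \tag{23}$$

*The equation for $b$.* For $|\zeta|\le1/2$, Taylor expansion gives
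$$\frac{\nu}{\cosh\kappa}=\zeta+\kappa\bar\zeta+\frac{\zeta^3}6+\frac{\zeta\bar\zeta^2}2+O(\kappa^2|\zeta|+|\zeta|^5),$$
$$\frac{\ell}{\cosh\kappa}=1+\Re(\zeta^2)+O(\kappa|\zeta|^2+|\zeta|^4).$$
Therefore
$$\frac{\nu^2}{\ell\cosh\kappa}=\zeta^2+2\kappa|\zeta|^2+\frac{|\zeta|^4}2-\frac{\zeta^4}6+O\big((\kappa^2|\zeta|^2+|\zeta|^6)e^{2|\zeta|}\big).$$
This last estimate also holds for $|\zeta|>1/2$, because $|\nu|^2/\ell\le\ell_*\le2e^{2|\zeta|}\cosh\kappa$.

Using $\mathbb E|\zeta|^4=2A^2+|B|^2$ and $\mathbb E\zeta^4=3B^2$, together with (13), we get
$$\frac{\mathbb E[\nu^2/\ell]}{\cosh\kappa}=B+D+\frac{|B|^2-B^2}2+O(\lambda^2A),\qquad \frac{\mathbb E\ell}{\cosh\kappa}=1+\Re B+O(\lambda A).$$
Dividing gives $b=B+D-B^2+O(\lambda^2A)$. Since $b-B=\alpha B$, (22) turns this into
$$\alpha B=D-B^2+O(\lambda D). \tag{24}$$

*The contradiction.* By (22) and (24), $|B|=O(D/|\alpha|)$. Since $\lambda\le\varepsilon_0|\alpha|$ and $D\le\lambda^2$, it follows that
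$$\lambda|B|=O(\varepsilon_0D),\qquad |B|^2=O(\varepsilon_0^2D),\qquad \alpha B=D\,(1+O(\varepsilon_0)).$$
We have $|1+\alpha|=1/r\le1$, so $\Re\alpha\le-|\alpha|^2/2$. Thus
$$|B|^2\,\Re\alpha\le-\tfrac12|\alpha B|^2=-\big(\tfrac12+O(\varepsilon_0)\big)D^2 .$$
On the other hand, multiply (24) by $\bar B$ and take real parts. By (22) and (23),
$$|B|^2\,\Re\alpha=(D-|B|^2)\,\Re B+O(\lambda|B|D)\ge-\big(\tfrac13+O(\varepsilon_0)\big)D^2 .$$
For small $\varepsilon_0$ these two bounds are incompatible. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Let $u$ be any subsequential limit constructed in Section 2.3. We show that $u=p$ on $\Omega$.

*The closed unit disc.* In the open disc $p$ is harmonic. So $u-p$ is subharmonic and nonpositive there, and it vanishes at $0$. By the maximum principle it vanishes identically. Upper semicontinuity of $u$ gives $u\ge p$ on the unit circle, so equality holds there too.

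*The set $\mathcal S$.* Proposition 7 gives (10).

*The part of $\mathcal E$ with $r>1$.* Since $c_0\le1/2$, we have $r\le2$. Hence
$$|\beta^{-2}-1|=\frac{|1-\beta|\,|1+\beta|}r\ge\frac{|\Im\beta|}2>0 .$$
As $h\downarrow0$, $\lambda$ tends to $z=rq(r)$. By (1), $z^2\le C(r-1)\le Cc_0(\Im\beta)^2$ with an absolute constant $C$. Choose $c_0$ so small that $2\sqrt{Cc_0}<\varepsilon_0$. Then Lemma 9 applies for all small $h>0$, and Proposition 8 gives (10).

Thus every subsequential limit equals $p$ on $\Omega$, and Theorem 3 gives (a).

For (b), note from (1) that $p$ has a locally Lipschitz gradient. So its distributional Laplacian has no singular part. It vanishes for $r<1$, and for $r>1$,
$$\Delta p=2\,(r\phi')'=(rq^2)'=2\pi\,\omega(r).$$
Now (b) follows from Theorem 3. ∎

**Proof of Corollary 2.** Part (a) is Theorem 1(a) at $\beta=it$, combined with the identity $\phi(r)=\log\cosh(rq)-rq^2/2$.

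For (b), consider the open set $\{1<r<1+c_0(\Im\beta)^2\}$. On this set $\omega$ is bounded below by a positive constant. Its intersection with the disc $|\beta-\beta_0|<\delta$ has positive area, which is at least a constant times $\delta^3$ when $\beta_0=\pm1$. Apply Theorem 1(b). ∎

**Proof of Proposition 4.** For real $b$, the limit $\mathcal P(b)=\lim N^{-1}\mathbb E\log Z_N(b)$ exists [10] and is convex, hence continuous. It satisfies $\mathcal P(b)<\log2+b^2/4$ for $|b|>1$ [4].

Put $\eta(s)=\log2+\phi(s)-s/2$. Then $\eta\ge0$, and $\eta(s)\to0$ as $s\to\infty$. For $\beta=x+i\tau$,
$$2p(\beta)=\log2+x^2+\eta(r)\ge\log2+x^2 .$$

Let $t=1/|\beta|<1$. In law, $H=\sqrt{1-t}\,H'+\sqrt t\,H''$, where $H'$ and $H''$ are independent copies of $H$. With $w=e^{\beta\sqrt{1-t}\,H'}$,
$$\mathbb E\big[|Z_N(\beta)|^2\,\big|\,H'\big]=e^{x^2t(N-1)}\sum_{\sigma,\rho}w(\sigma)\overline{w(\rho)}\,e^{-rtN(1-R^2)/2}.$$
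The kernel is symmetric and has positive entries, and each of its row sums is $e^{N\eta(rt)+o(N)}$. So the double sum is at most $e^{N\eta(rt)+o(N)}\sum_\sigma|w(\sigma)|^2$. By the conditional Jensen inequality,
$$\limsup_N2f_N(\beta,0)\le x^2t+\eta(|\beta|)+\mathcal P\big(2x\sqrt{1-t}\big).$$
As $|\tau|\to\infty$, the right side tends to $\mathcal P(2x)$, which is less than $\log2+x^2$. ∎
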